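\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Exact balance and the Minimum Bisection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Minimum Bisection, with exactly equal sides, has the same
approximability as bicriteria Small-Set Expansion, up to a factor of
$O((\log\log n)^2)$. More generally, an $\alpha$-approximation for the latter
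problem yields an $O(\alpha(\log\log n)^2)$-approximation for the cheapest cut
of an exactly prescribed, polynomially bounded, integer weight. Together with a
rounding scheme based on embeddings of negative type metrics, this gives a
randomized polynomial-time algorithm for Minimum Bisection with ratio
$O((\log n)^{3/4}(\log\log n)^2)$.
\end{abstract}

\section{Introduction}

Geometric methods have been very successful for cut problems in which the sizes
of the two sides are flexible. Leighton and Rao~\cite{LR99} approximated the
uniform Sparsest Cut within $O(\log n)$, and Arora, Rao and Vazirani~\cite{ARV}
brought the ratio down to $O(\sqrt{\log n})$. Arora, Lee and Naor~\cite{ALN}
extended this to general demands, at the price of a factor $\log\log n$, by
embedding metrics of negative type into Hilbert space. Chang, Naor and
Ren~\cite{CNR} removed that factor, matching the integrality gap of Naor and
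Young~\cite{NY}.

The Minimum Bisection problem asks for the cheapest cut with exactly $n/2$
vertices on each side. The methods above return a cut that is only roughly
balanced. They can be applied again to correct the imbalance, but there are
$\log n$ scales to correct, and each may cost as much as the first cut. This
factor appears in the reduction of Feige and Krauthgamer~\cite{FK}, which turns
an $\alpha$-approximation for Sparsest Cut into an $O(\alpha\log n)$-approximation
for Minimum Bisection. R\"acke~\cite{R08} obtained the ratio $O(\log n)$ by
approximating the graph by a distribution over trees, and as far as we know this
is still the best published bound. One is led to the following question.

\medskip
\emph{How much harder is it to meet a size constraint exactly than to meet it
approximately?}

\medskip\noindent
We show that the difference is at most a factor $O((\log\log n)^2)$.

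Let $G=(V,E)$ be an $n$-vertex graph with nonnegative capacities, and let
$\delta(S)$ be the total capacity of the edges leaving $S\subseteq V$. In the
\emph{Exact Cut} problem we are also given weights $w:V\to\Z$ of either sign,
with $\|w\|_1\le n^{O(1)}$, and a target $k$. The goal is to minimize
$\delta(S)$ subject to $w(S)=k$. Minimum Bisection is the case $w\equiv1$,
$k=n/2$. The problem with an approximate size constraint is the following
weighted, bicriteria form of Small-Set Expansion~\cite{RST,BFK}.

\begin{definition}\label{def:sse}
An \emph{$\alpha$-approximation for Small-Set Expansion} is a randomized
polynomial-time algorithm which receives an $n$-vertex graph, a measure $\mu$ on
its vertices, and numbers $s,\phi>0$. If some set $X$ has $0<\mu(X)\le s$ and
$\delta(X)\le\phi\mu(X)$, then with probability at least $\frac12$ it returns a
set $S$ with
$$
0<\mu(S)\le\tfrac32 s\qquad\text{and}\qquad\delta(S)\le\alpha(n)\,\phi\,\mu(S).
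$$
\end{definition}

\begin{theorem}\label{thm:main}
Let $1\le\alpha(n)\le(\log n)^{O(1)}$ be nondecreasing. If Small-Set Expansion
has an $\alpha$-approximation, then Exact Cut has a randomized polynomial-time
approximation algorithm with ratio
$$
O\left(\alpha(Cn)\cdot(\log\log n)^2\right),
$$
where $C$ is a universal constant.
\end{theorem}

In the other direction, an algorithm for Minimum Bisection gives one for
Small-Set Expansion with only a constant loss (Claim~\ref{claim:converse}). So
the best achievable power of $\log n$ is the same for the two problems.

\medskip\noindent{\bf Related work.}
For sets of measure $\rho\mu(V)$, Bansal et al.~\cite{BFK} approximate Small-Set
Expansion within $O(\sqrt{\log n\log(1/\rho)})$, using the orthogonal separators
of Chlamtac, Makarychev and Makarychev~\cite{CMM}. This is of order $\log n$ when
$\rho$ is polynomially small. Anand, Lee, Li and Saranurak~\cite{ALLS} obtain
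ratios that depend on the number of edges in the optimal cut. With the same
parameter, Minimum Bisection is fixed-parameter tractable~\cite{CLPPS}, and
single-exponential algorithms were found recently~\cite{AKW,Kum}. On the negative
side, two recent preprints show that uniform Sparsest Cut is NP-hard to
approximate within any constant~\cite{OAIhard}, and that its standard
semidefinite relaxation has integrality gap $(\log n)^{1/2-o(1)}$~\cite{OAIgap}.

\subsection{Algorithmic application: Minimum Bisection}

In Section~\ref{sec:sse} we show that $\alpha(n)=O((\log n)^{3/4})$ is attainable
for sets of every size. With Theorem~\ref{thm:main}, this gives the following.

\begin{theorem}\label{thm:alg}
There is a randomized polynomial-time algorithm for Exact Cut, and in particular
for Minimum Bisection, with approximation ratio
$$
O\left((\log n)^{3/4}\cdot(\log\log n)^2\right).
$$
\end{theorem}

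The same ratio follows for cutting off exactly $k$ vertices, and hence for
minimizing $\delta(S)/|S|$ over $0<|S|\le s$ with no violation of the size bound.
Any fixed number of polynomially bounded weight functions can be packed into
one. So the ratio also holds for bisecting a fixed number of vertex classes
simultaneously.

\bigskip\noindent{\bf Structure of the paper:}
Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:light} shows
how to optimize a linear function over cuts of bounded capacity, which is the
main graph-theoretic tool. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:proof} and Theorem~\ref{thm:alg} in Section~\ref{sec:sse}.
Section~\ref{sec:conclude} lists what remains open.

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

\noindent{\bf Remarks on notation.}
We write $A\lesssim B$ for $A=O(B)$, and $\polylog$ for a quantity bounded by
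$(\log n)^{O(1)}$. Constants may depend on the exponents in the bounds on
$\|w\|_1$ and $\alpha$, and $n$ is assumed large. Every auxiliary graph has
$O(n)$ vertices. In Sections~\ref{sec:light} and~\ref{sec:proof}, $\alpha$ is the
ratio for Small-Set Expansion on such graphs, and
$$
\beta=\alpha\log\log n .
$$
The capacity between disjoint sets is $c(A,B)$, and $\delta_H$ is the cut
function of a graph $H$. For a function $f$ on vertices we put
$f(S)=\sum_{v\in S}f(v)$. In a rooted tree $T$, the subtree of $v$ is $T_v$.
``We can find'' means that a randomized polynomial-time algorithm does so. By
repetition, all failure probabilities are exponentially small, and we ignore
them.

\medskip
A dynamic program on a tree approximating $G$ solves Exact Cut within a
polylogarithmic factor. This is affordable on a $1/\polylog$ fraction of the
optimum. The plan is to solve most of the instance approximately, and to use
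trees on the rest to cancel the error.

First we break the graph into independent pieces, each of which is either not
cut by the optimal solution or carries a $1/\polylog$ fraction of its cost
(Lemma~\ref{lem:pieces}). We repeatedly halve the optimal \emph{cost} in a piece,
so $O(\log\log n)$ rounds suffice where halving the \emph{size} would need
$\log n$. We do not know where the cost lies, but $O(\log n)$ bits of advice per
branch are enough, and these can be enumerated.

Now suppose the optimal solution has weight $k_i$ in the $i$th piece. Call $t$ a
\emph{switch} of this piece if a tree provides fairly cheap sets of weights
$k_i+t$ and $k_i-t$. Any set of polynomially bounded integers is generated, with
coefficients $0,\pm1$, by $O(\log n)$ of its members. It follows that a few
pieces can cancel any short combination of the switches of all the others. So it
suffices to find in every piece a cheap random set whose error, written in a
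basis of switches, is bounded and has mean close to zero (Lemma~\ref{lem:list}).
The errors of $q$ pieces then add up to roughly $\sqrt q$, which a small fraction
of the pieces can absorb (Lemma~\ref{lem:absorb}).

We will see that the coordinates of the error in this basis are, in effect,
linear functions of the set. By duality, we then have to minimize a linear
function plus the capacity of a cut. This is a minimum cut problem. However, the
errors are bounded only if the cut is \emph{light}, that is, if its capacity is
at most $\polylog$ times the optimal cost in the piece. Finding light cuts is the
subject of the next section.

\section{Light cuts}\label{sec:light}

\subsection{Three tools}

We use the tree cut sparsifiers introduced by R\"acke~\cite{R02}, in the
following form~\cite{HHR,RS}. Given a connected graph with polynomially bounded
integer capacities, we can find a tree of height $O(\log n)$, with $O(n)$ nodes,
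whose leaves are the vertices of the graph. Each tree edge receives the capacity
of the cut that it induces in the graph. Every vertex set $X$ then extends to a
set of nodes whose boundary in the tree has capacity at most
$\polylog\cdot\delta(X)$.

\begin{lemma}[Trees]\label{lem:tree}
There is $Q=\polylog$ such that, given a graph $H$ and $\lambda>0$, we can find a
capacitated tree $T$, with $O(n)$ nodes and diameter at most $Q$, and a map
$\iota:V(H)\to V(T)$ with the following properties.
\begin{enumerate}
\item Every edge of $T$ has capacity at most $Q\lambda$, and at least the total
capacity of the edges $uv$ of $H$ for which it separates $\iota(u)$ from
$\iota(v)$.
\item If $\delta_H(X)\le\lambda$, then $X=\iota^{-1}(\hat X)$ for some $\hat X$
with $\delta_T(\hat X)\le Q\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract edges of capacity greater than $\lambda$, and round the capacity of
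every pair up to a positive multiple of $\lambda/|V(H)|^2$. Cuts of capacity at
most $\lambda$ survive, with capacity at most $2\lambda$. Take a tree cut
sparsifier and contract its edges of capacity greater than $Q\lambda$.
\end{proof}

The next statement is the regret bound for online gradient descent~\cite{Zin}.

\begin{fact}[Minimax]\label{fact:minimax}
Let $\Omega$ be a cube or an $\ell_1$-ball of diameter $A$, and let $\xi>0$.
Suppose that for any given $x\in\Omega$ we can find, within a certain family of
convex $B$-Lipschitz functions, a member $\Gamma$ with $\Gamma(x)\ge0$. Then
$O(1+(AB/\xi)^2)$ such calls produce members of the family whose average is at
least $-\xi$ on all of $\Omega$.
\end{fact}

Small-Set Expansion enters the proof of Theorem~\ref{thm:main} only through the
following lemma. Its improvement step is the one used by Lang and
Rao~\cite{LaR}.

\begin{lemma}[Peeling]\label{lem:peel}
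Given a graph $F$, a measure $\mu$ and $s,\phi>0$, we can partition $V(F)$ into
parts of measure at most $\frac32s$ and one further part $R$, so that the
following holds whenever $\mu(X)\le s$. The edges that join different parts and
have both ends in $X$ have total capacity at most $\delta_F(X)+\phi\mu(X)$, and
$\mu(X\cap R)\le\alpha\delta_F(X)/\phi$.
\end{lemma}

\begin{proof}
Start with $R=V(F)$. Run the algorithm of Definition~\ref{def:sse} on $F[R]$ with
parameters $s$ and $\phi/\alpha$. If it finds no valid set, stop; the bound on
$\mu(X\cap R)$ then holds. Otherwise, by a minimum cut computation, choose a
subset $A$ of its output that minimizes $\delta_{F[R]}(A)-\phi\mu(A)$. The output
itself has nonpositive value, so we can take $A\ne\emptyset$. Make $A$ a part,
remove it from $R$, and repeat.

Comparing $A$ with $A\setminus X$ gives
$$
c(A\cap X,R\setminus A)\le c(A\cap X,A\setminus X)+\phi\mu(A\cap X).
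$$
Summing over the parts completes the proof.
\end{proof}

\subsection{Cores and rerouting}

We would like to peel around every node of the tree in Lemma~\ref{lem:tree}. Done
directly, this charges an edge once for each level. To avoid that, we first give
each node a region of its own, by a form of region growing~\cite{LR99}.

\begin{lemma}[Cores]\label{lem:core}
Let $H$ be a graph of total capacity $O(n\Delta)$, and let $h\in U\subseteq V(H)$
with $\delta_H(U)\le\Delta$. We can find a distribution over sets $C$, with
$h\in C\subseteq U$ and $\delta_H(C)\le Q^{O(1)}\Delta$, such that for all
$X\subseteq U\setminus\{h\}$,
$$
\E\,c(X\cap C,V(H)\setminus C)\le
\tfrac12\,\E\,\delta_{H[C]}(X\cap C)+\frac{\delta_{H[U]}(X)}{Q}+\frac{\Delta}{n^2}.
$$
\end{lemma}

\begin{proof}
For $x\in[0,1]^U$ with $x(h)=0$, let $I_C=\sum_{uv\subseteq C}c_{uv}|x(u)-x(v)|$
and $O_C=\sum_{u\in C,v\notin C}c_{uv}x(u)$. The function
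$\frac12I_C+I_U/Q-O_C$ is convex in $x$. By Fact~\ref{fact:minimax}, it suffices
to make it nonnegative for one given $x$.

Take $C=\{v\in U:x(v)\le t\}$. Put $\partial(t)=\delta_{H[U]}(C)$ and
$F(t)=\int_0^t\partial$. Then $F(1)=I_U$, and
$$
F(t)=I_C+\sum_{u\in C,\,v\in U\setminus C}c_{uv}(t-x(u))\ge I_C .
$$
Hence $O_C\le t(\partial(t)+\Delta)-F(t)+I_C$, and it is enough to have
\begin{equation}\label{eq:radius}
t(\partial(t)+\Delta)\le\tfrac12F(t)+F(1)/Q .
\end{equation}
For $j\ge0$ let $t_j$ be the least $t\ge0$ with $\partial(t)\le2^j\Delta$. Put
$p_j=2^j\Delta t_j$ and $P_j=\sum_{i\ge j}p_i$, a finite sum. Since
$\partial(t)>2^i\Delta$ for $t<t_i$, we have $F(t_j)\ge P_j/2$. At $t=t_j$ the
left side of~\eqref{eq:radius} is at most $2p_j$. So~\eqref{eq:radius} holds at
$t_j$ if $p_j\le P_j/8$. If this fails for every $j<J$, then
$2p_J\le2(7/8)^JP_0\le4(7/8)^JF(1)$, and~\eqref{eq:radius} holds at $t_J$ for a
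suitable $J=O(\log Q)$. In both cases $\delta_H(C)\le(2^J+1)\Delta$.
\end{proof}

A \emph{hierarchy} on a set $N$ with root $\rho$ assigns an \emph{owner} to every
other node, in such a way that following owners always leads to $\rho$. We write
$N_h$ for the set consisting of $h$ and all nodes that it owns, directly or
indirectly. Nodes with the same owner are \emph{peers}.

\begin{lemma}[Rerouting]\label{lem:reroute}
Given a graph $H$, a vertex $o$ and $\lambda>0$, we can sample a graph $H'$ on a
set $N$, a map $\iota:V(H)\to N$, and a hierarchy on $N$ with root $\iota(o)$,
such that the following hold for some $W=\polylog\cdot\lambda\ge\lambda$.
\begin{enumerate}
\item[(a)] $\delta_H(\iota^{-1}Y)\le\delta_{H'}(Y)$ for all $Y\subseteq N$, and
$\delta_H(\iota^{-1}N_h)\le W$ for all $h$.
\item[(b)] Every edge of $H'$ joins a node to its owner or to a peer. The edges
from any one node to its owner and its peers have total capacity at most $W$.
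\item[(c)] Every class of peers is ordered so that the edges from any initial
segment to the rest of the class have total capacity at most $W$.
\item[(d)] If $\delta_H(X)\le\lambda$, then with probability at least $\frac12$
we have $X=\iota^{-1}(\hat X)$ for a set with
$\delta_{H'}(\hat X)\lesssim\beta\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $T$ and $\iota$ from Lemma~\ref{lem:tree}, let $N=V(T)$, and root $T$ at
$\rho=\iota(o)$. Let $H_0$ be the image of $H$ in $N$, together with a copy of
$T$ whose capacities are divided by $Q$. For every $Z\subseteq N$, the edges of
$H_0$ whose path in $T$ meets both $Z$ and $N\setminus Z$ have total capacity at
most
\begin{equation}\label{eq:paths}
2\delta_T(Z)\le2Q\,\delta_{H_0}(Z).
\end{equation}
In particular $\delta_{H_0}(T_h)\le\Delta:=2Q\lambda$ for all $h$, and the total
capacity of $H_0$ is $O(n\Delta)$. For the analysis, fix $X$ as in (d) and take
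$\hat X$ from Lemma~\ref{lem:tree}. Then $\delta_{H_0}(\hat X)\le2\lambda$.

\smallskip\noindent\emph{Step 1: the hierarchy.}
We keep a current graph, initially $H_0$, and process the nodes $h\ne\rho$ in
order of decreasing depth. Let $U_h$ be the set of nodes of $T_h$ that are still
present. Its boundary has capacity $\delta_{H_0}(T_h)$. Sample a core $C_h$ by
Lemma~\ref{lem:core}, and make $h$ the owner of $C_h\setminus\{h\}$. Let $B_h$ be
the graph on $C_h$ obtained by merging all nodes outside $C_h$ into $h$. Then, in
the current graph, merge $C_h$ into $h$. At the end, $B_\rho$ is the current
graph, $C_\rho$ is its vertex set, and $\rho$ owns the other nodes of $C_\rho$.

We have $N_h\subseteq T_h$ and $\delta_{H_0}(N_h)\le\Delta':=Q^{O(1)}\Delta$.
Each step replaces an edge $uv$ leaving $C_h$ by the path $u,h,v$. So the cuts of
$\bigcup_hB_h$ dominate those of $H_0$.

Let $X_h$ be whichever of $C_h\cap\hat X$ and $C_h\setminus\hat X$ avoids $h$,
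and let $\lambda_h=\delta_{B_h}(X_h)$. For $h\ne\rho$ write
$\lambda_h=a_h+e_h$, where $a_h$ comes from edges inside $C_h$ and $e_h$ from
edges that left $C_h$. Processing $h$ increases the capacity of the cut $\hat X$
in the current graph by at most $e_h-a_h$. By Lemma~\ref{lem:core},
$$
\E e_h\le\tfrac12\E a_h+\E d_h/Q+\Delta/n^2,
$$
where $d_h$ is the capacity of this cut inside $U_h$. The sets $U_h$ at one depth
are disjoint. So each of the at most $Q$ depths multiplies the expected capacity
of the cut by at most $1+1/Q$, apart from additive errors of $O(\lambda)$ in
total. The expected capacity therefore stays $O(\lambda)$, and
$\sum_h\E d_h/Q\lesssim\lambda$. Since
$\lambda_\rho\le2\lambda+\sum_h(e_h-a_h)$, we get
$\E\lambda_\rho+\frac12\sum_h\E a_h\lesssim\lambda$, and then also
$\sum_h\E e_h\lesssim\lambda$. Thus for a constant $C_0$, with probability at
least $\frac23$,
\begin{equation}\label{eq:good}
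\textstyle\sum_h\lambda_h\le C_0\lambda .
\end{equation}

\smallskip\noindent\emph{Step 2: peeling.}
Fix $h$, possibly the root. Call an edge of $B_h-h$ \emph{transversal} if its
ends lie in different components of $T-h$. Let $\mu(v)$ be the capacity of the
transversal edges at $v$. The set $Z=\bigcup_{v\in X_h}N_v$ avoids $h$ and has
$\delta_{H_0}(Z)=\lambda_h$. A transversal edge comes from an edge of $H_0$ whose
tree path contains $h$. So $\mu(X_h)\le4Q\lambda_h$ by~\eqref{eq:paths}.

Apply Lemma~\ref{lem:peel} to $B_h-h$ with $s=4C_0Q\lambda$ and $\phi=2^{-j}$,
for $j=\lceil\log_2Q\rceil,\ldots,1,0$, each time to the part $R$ left by the
previous application. Divide the last $R$ according to the components of $T-h$.
Then replace every edge $uv$ between different parts by the path $u,h,v$. Let
$H'$ be the union over $h$ of the resulting graphs.

Properties (a) and (b) are now clear, since a node $v$ owned by $h$ has degree
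$\delta_{H_0}(N_v)\le\Delta'$ in $B_h$. For (d), assume~\eqref{eq:good}, so that
$\mu(X_h)\le s$. Replacing an edge by a path increases the cut only if both ends
lie in $X_h$. The capacity of such edges is at most $5\lambda_h$ in the first
application of Lemma~\ref{lem:peel}, at most $(1+2\alpha)\lambda_h$ in each later
one, and at most $\alpha\lambda_h$ in the final division. Hence
$\delta_{H'}(\hat X)\lesssim\alpha\log Q\sum_h\lambda_h\lesssim\beta\lambda$.

\smallskip\noindent\emph{Step 3: the order.}
List the nodes owned by $h$ part by part, and within a part in a preorder of $T$.
An initial segment ending at $x$ divides at most one part $A$. If it separates
the ends of an edge $uv$ of $A$, then the lowest common ancestor $g$ of $u$ and
$v$ in $T$ is one of the at most $Q+1$ nodes on the path from $x$ to $h$. We bound
the capacity of the edges of $A$ that have a given $g$.

If $g=h$, these edges are transversal, so their capacity is at most $\frac32s$.
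Suppose $g\ne h$. The edges with $g$ as an endpoint have capacity at most
$\Delta'$. Any other such edge $uv$ comes from an edge $u'v'$ of $H_0$ with
$u'\in N_u\subseteq T_u$ and $v'\in N_v\subseteq T_v$, whose tree path contains
$g$. The node $u$ was still present after $g$ was processed, so $u'\notin N_g$.
By~\eqref{eq:paths} with $Z=N_g$, these edges have capacity at most $2Q\Delta'$.
This proves (c).
\end{proof}

\subsection{Linear optimization over light cuts}

In a graph with two \emph{terminals} $o_0,o_1$, a \emph{cut} will mean a set that
contains $o_1$ and not $o_0$.

\begin{theorem}[Light cuts]\label{thm:light}
Let $H$ be a graph with two terminals, $\lambda>0$ and $K\ge1$. Let $\ell$ be an
affine function of the indicator vector of a cut, with
$|\ell(Y)|\le K(\delta_H(Y)+\lambda)$ for all cuts $Y$. Let $X$ be an unknown cut
with $\delta_H(X)\le\lambda$. Then we can find a cut $Y$ with
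$$
\delta_H(Y)\le\polylog\cdot K\lambda\qquad\text{and}\qquad
\delta_H(Y)+\ell(Y)\le\ell(X)+O(\beta\lambda).
$$
The implicit constants do not depend on $K$.
\end{theorem}

\begin{proof}
Let $S$ be a minimum cut. Every cut is $S\sd D$ for a set $D$ avoiding both
terminals, and $|\delta_H(S\sd D)-\delta_H(D)|\le\lambda$. We work with $D$ and
the linear function $\ell(S\sd D)-\ell(S)$, and merge the terminals into one
vertex $o$. After changing $K$ and $\lambda$ by constant factors, we may thus
assume that cuts are the sets avoiding $o$ and that $\ell$ is linear.

Apply Lemma~\ref{lem:reroute}, and evaluate $\delta_H$ and $\ell$ on subsets of
$N$ through $\iota^{-1}$. By a minimum cut computation, find $Y_1$ minimizing
$2\delta_{H'}+\ell$ among the sets that avoid the root. If
$\delta_{H'}(Y_1)\le8KW$, return $Y_1$. By (a) and (d), it meets the requirements
with probability at least $\frac12$.

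Suppose instead that $\delta_{H'}(Y_1)>8KW$. Charge each edge cut by $Y_1$ to an
endpoint that is not the owner of the other endpoint. By (b), a node receives at
most $W$. Choose $h$ lowest in the hierarchy such that $N_h\setminus\{h\}$
receives more than $8KW$. For every $v$ owned by $h$, the set $N_v$ receives at
most $8KW+W$. So there is an initial segment of these $v$ for which
$Z=\bigcup N_v$ receives an amount $M\in(8KW,17KW]$.

Let $D$ be the set of nodes of $Z$ that $Y_1$ separates from $h$. By (b) and (c),
the edges leaving $Z$ end at $h$, except for edges of total capacity at most $W$.
Therefore
$$
\delta_{H'}(D)\le M+W\qquad\text{and}\qquad
\delta_{H'}(Y_1\sd D)\le\delta_{H'}(Y_1)-M+W .
$$
The minimality of $Y_1$ gives $\ell(Y_1)-\ell(Y_1\sd D)\le-2(M-W)$. If
$h\notin Y_1$, the left side is $\ell(D)$, and we return $Y=D$. If $h\in Y_1$,
the left side is $-\ell(D)$, and we return $Y=N_h\setminus D$. In the second case
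$h$ is not the root, and $\ell(N_h)\le2KW$ by (a). In both cases
$\delta_H(Y)\le M+2W$, and
$$
\delta_H(Y)+\ell(Y)\le-M+4W+2KW\le-2K\lambda\le\ell(X).
$$
Finally, we repeat the procedure and keep the set with the least value of
$\delta_H+\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Fix an optimal solution $X$, and let $\OPT=\delta(X)$. If $\OPT=0$, the problem
is a subset sum over connected components, with polynomially bounded numbers.
Otherwise, guess the largest capacity $c^*$ in the optimal cut, contract all
larger edges, and round the others up to multiples of $c^*/n^2$. This at most
doubles the optimum. After rescaling, the capacities are polynomially bounded
integers and $\OPT\ge1$.

A \emph{piece} consists of a set $P\subseteq V$, the graph $G[P]$, and some edges
from $P$ to two terminals $o_0,o_1$. We identify $Y\subseteq P$ with the cut
$Y\cup\{o_1\}$, and write its capacity as
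$$
\cost_P(Y)=\delta_P(Y)+u_P(Y),
$$
where $\delta_P$ counts edges of $G[P]$ and $u_P$ counts terminal edges. For
$Y\subseteq V$ these functions are evaluated at $Y\cap P$. A piece is
\emph{uncut} if $X\cap P\in\{\emptyset,P\}$.

To \emph{split} a piece, we choose a partition of $P$ and a terminal. Every edge
between different parts is replaced by two edges of the same capacity, from its
ends to the chosen terminal. Each part becomes a piece. This is a variant of the
labelled decompositions of~\cite{FK}. After any sequence of splits starting from
$G$, we have $\delta(Y)\le\sum_P\cost_P(Y)$ for all $Y$. The \emph{overhead} of a
split is the increase in $\sum_P\cost_P(X)$. It is twice the capacity of the
replaced edges whose ends are both on the side of $X$ opposite to the chosen
terminal.

Let $L=\lceil\log n/\log\log n\rceil$. We allow three \emph{moves} on a piece $P$.
\begin{itemize}
\item \emph{Mark.} Choose a power of two $\lambda$. Apply Lemma~\ref{lem:tree} to
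$G[P]$ and $\lambda$, and root $T$ arbitrarily. Choose a node $g$ with
$|\iota^{-1}(T_g)|\ge2^{-L}|P|$. The \emph{cells} are the preimages of $g$ and of
the components of $T-g$. Let $\mu(v)$ be the capacity of the edges of $G[P]$ from
$v$ to other cells. Sub-pieces inherit $\lambda$, $\mu$ and the cells until the
next Mark.
\item \emph{Peel.} Choose a terminal and a power $s$ of $6/5$. Split along the
partition given by Lemma~\ref{lem:peel} for $G[P]$, $\mu$, $s$ and
$\phi=3\alpha\lambda/s$.
\item \emph{Separate.} Choose a terminal, and split along the cells.
\end{itemize}
Both $\lambda$ and $s$ lie between $1/n$ and $n^{O(1)}$, and there are at most
$(Q+1)2^L$ choices of $g$. So a Mark is described by $L+O(\log\log n)$ bits, and
the other moves by $O(\log\log n)$ bits. A \emph{schedule} applies moves
recursively, with separate choices in different pieces. Its \emph{length} is the
largest number of bits used along a branch.

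\begin{lemma}[Light pieces]\label{lem:pieces}
For every $K=\polylog$ there is a schedule of length $O(\log n)$ whose final
pieces satisfy $\sum_P\cost_P(X)\lesssim\beta\log\log n\cdot\OPT$, and each of
which is uncut or has $\cost_P(X)\le\OPT/K$.
\end{lemma}

\begin{proof}
Let $m$ be a nonzero measure on a piece $P$; it may depend on $X$. We describe a
\emph{round}, after which every sub-piece $P'$ is uncut, or has
$m(P')\le m(P)/2$, or has $|P'|<2^{-L}|P|$.

Mark $P$ with the least power of two $\lambda\ge\delta_P(X)+1/n$. Let $g$ be a
deepest node for which $\iota^{-1}(T_g)$ has $m$-measure greater than $m(P)/2$
and at least $2^{-L}|P|$ vertices. The cell $\iota^{-1}(g)$ is uncut, and every
other cell satisfies one of the other two alternatives.

For $P'\subseteq P$, let $s(P')=\min\{\mu(P'\cap X),\mu(P'\setminus X)\}$. An
edge between different cells has a tree path through $g$. If it has an end on the
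side of $\hat X$ that avoids $g$, this path crosses the cut $\hat X$. Hence
$s(P)\le2\delta_T(\hat X)\le2Q\lambda$.

We follow the sub-piece $P'$ with $m(P')>m(P)/2$, for as long as there is one. In
every split of $P'$ we choose the terminal on the side of larger $\mu$-measure.
If $s(P')>\lambda$, Peel with $s\in[s(P'),\frac65s(P')]$. By
Lemma~\ref{lem:peel}, the overhead is $O(\alpha\lambda)$ and every part $P''$ has
$s(P'')\le\frac34s\le\frac9{10}s(P')$. After $O(\log\log n)$ such moves we have
$s(P')\le\lambda$, and we Separate with overhead at most $\lambda$. This ends the
round. Its overhead is $O(\beta\lambda)$, and it uses $L+O((\log\log n)^2)$ bits
along each branch.

Let $K'=\polylog$, and suppose $m(P)\le\polylog\cdot\OPT$. A \emph{phase} repeats
rounds until every sub-piece is uncut or has $m$-measure at most $\OPT/K'$. Along
a branch the measure can be halved $O(\log\log n)$ times, and the size can drop
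by a factor $2^L$ only $O(\log\log n)$ times. So a phase has length $O(\log n)$.
The $j$th rounds of different branches act on disjoint pieces. So the total
overhead of a phase is
$$
O(\beta\log\log n)\cdot\left(\delta_P(X)+|P|/n\right).
$$

Run one phase on $V$, where $m(v)$ is $1/n$ plus the capacity of the edges at $v$
cut by $X$. Every resulting piece $P$ is uncut or has
$\delta_P(X)+|P|/n\le\OPT/K'$. On each piece of the second kind run another
phase, where $m(v)$ is the capacity of the terminal edges at $v$ that exist at
this moment and are cut by $X$. A final piece is then uncut or has cost
$O(\beta\log\log n)\cdot\OPT/K'$. Take $K'$ to be a large multiple of
$K\beta\log\log n$.
\end{proof}

The \emph{span} of a set of integers will mean the set of its combinations with
coefficients in $\{0,\pm1\}$. Suppose we choose integers from
$[-\|w\|_1,\|w\|_1]$ one at a time, each outside the span of the previous ones.
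Then their subset sums are distinct. Counting these sums shows that the process
stops after at most $r$ steps, for some $r=O(\log n)$, which we now fix. This is
the usual argument for dissociated sets; see~\cite{ES} for its use in integer
programming.

A subset $Y$ of a piece has \emph{type $(k,\lambda)$} if $w(Y)=k$ and
$\delta_P(Y)+u_P(Y)/\beta\le\lambda$. Put $K_0=8\beta Q$ and $\e=1/(r^3K_0)$.

\begin{lemma}[Unbiased lists]\label{lem:list}
There is $K_1=\polylog$ with the following property. Given a piece $P$ and
numbers $k,\lambda$ such that $P$ has a subset of type $(k,\lambda)$, we can find
a list $\mathcal L$ of subsets of $P$ and a set of integers $\Sigma=-\Sigma\ni0$
such that:
\begin{enumerate}
\item[(a)] For every $t\in\Sigma$, the list contains a set of weight $k+t$ and
cost at most $K_0\lambda$.
\item[(b)] There are $b\in\Sigma^r$ and a random pair
$(Y,z)\in\mathcal L\times\Z^r$ with
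$$
w(Y)=k+\langle z,b\rangle,\qquad\|z\|_\infty\le K_1,\qquad
\|\E z\|_\infty\le\e,\qquad\E\,\cost_P(Y)\lesssim\beta\lambda .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H_P$ be the piece with its terminal capacities divided by $\beta$. Apply
Lemma~\ref{lem:tree} to $H_P$ and $\lambda$, and put $\tau=Q\lambda$. We transfer
the weights, edges and terminals to $V(T)$ by $\iota$, and root $T$ at $o_0$. A
cut $Y$ of $T$ gives a subset of $P$ with the same weight and with cost at most
$\beta\delta_T(Y)$. The assumed subset gives a cut $X^*$ of $T$ with $w(X^*)=k$,
$\delta_T(X^*)\le\tau$ and $\delta_{H_P}(X^*)\le\lambda$. On a tree, the cheapest
set with a prescribed weight, and with prescribed sides for some nodes, is found
by dynamic programming.

\smallskip\noindent\emph{Step 1: switches.}
Find a cut $S$ with $w(S)=k$ and $\delta_T(S)\le\tau$. Let $\Sigma$ be the set of
$t$ for which there are cuts of weights $k+t$ and $k-t$, both with
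$\delta_T\le8\tau$. Putting such cuts in the list gives (a). Choose
$b\in\Sigma^r$ whose span contains $\Sigma$, padding with zeros if necessary.

Let $w'=-w$ on $S$ and $w'=w$ elsewhere, so that $w(S\sd D)=k+w'(D)$. Call $D$
\emph{neutral} if it avoids the terminals, $w'(D)=0$ and $\delta_T(D)\le2\tau$.
The set $D^*=X^*\sd S$ is neutral. Call $C$ a \emph{fragment} if it lies in a
neutral set $D$ and $\delta_T(C)\le5\tau$. In that case the cuts $S\sd C$ and
$S\sd(D\setminus C)$ show that $w'(C)\in\Sigma$. So we can fix
$\sigma(C)\in\{0,\pm1\}^r$, depending only on $w'(C)$, with
$\langle\sigma(C),b\rangle=w'(C)$, and with $\sigma(C)=0$ when $w'(C)=0$.

A \emph{short relation} is a vector $e\in\{-3,\ldots,3\}^r$ with
$\langle e,b\rangle=0$. These can be listed in polynomial time. Let $\Lambda$ be
the lattice they generate, and write $\equiv$ for congruence modulo $\Lambda$. If
a fragment is the disjoint union of fragments $C$ and $C'$, then
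\begin{equation}\label{eq:add}
\sigma(C\cup C')\equiv\sigma(C)+\sigma(C').
\end{equation}

\smallskip\noindent\emph{Step 2: making $\sigma$ linear.}
For a fragment $C$ with $\delta_T(C)\le4\tau$, every $C\cap T_v$ is a fragment.
Define
$$
\Pi_C(v)=\sigma(C\cap T_v)-\sum_{u\text{ child of }v}\sigma(C\cap T_u).
$$
Then $\sum_v\Pi_C(v)=\sigma(C)$, and $\langle\Pi_C(v),b\rangle=w'(v)$ for
$v\in C$. If $v\notin C$, then any union of the sets $C\cap T_u$, over children
$u$ of $v$, has boundary at most $\delta_T(C)$ and is a fragment. Repeated use
of~\eqref{eq:add} then gives $\Pi_C(v)\equiv0$.

Let $D$ be neutral and $\delta_T(J)\le2\tau$. By~\eqref{eq:add} we have
$\Pi_D\equiv\Pi_{D\cap J}+\Pi_{D\setminus J}$. Consequently
\begin{equation}\label{eq:restrict}
\Pi_{D\cap J}(v)\equiv{\bf1}_{D\cap J}(v)\,\Pi_D(v)\qquad\text{for all }v .
\end{equation}
In particular, if $v$ lies in two neutral sets $D$ and $D'$, then
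$\Pi_D(v)\equiv\Pi_{D\cap D'}(v)\equiv\Pi_{D'}(v)$.

Call $v$ \emph{free} if it lies in a neutral set. For each free $v$, find such a
set $D$ and put $\Pi(v)=\Pi_D(v)$. For other nodes put $\Pi(v)=0$. Let $\pi(v)$
be the orthogonal projection of $\Pi(v)$ onto $\Lambda^\perp$.
Summing~\eqref{eq:restrict} over $v$ gives
$\Pi(D^*\cap J)\equiv\sigma(D^*\cap J)$. Hence
$$
\pi(D^*)=0,\qquad\text{and}\qquad
\|\pi(D^*\cap J)\|_\infty\le r\quad\text{whenever }\delta_T(J)\le2\tau .
$$

Now let $C\subseteq D^*$ be arbitrary. We have ${\bf1}_C=\sum\pm{\bf1}_{T_u}$,
where $u$ runs over the lower ends of the tree edges cut by $C$. Sort these terms
into at most $2Q$ classes by depth and sign. The subtrees in a class are
disjoint, and each has boundary at most $\tau$. So each class can be packed into
sets $J$ with $\delta_T(J)\le2\tau$, all but one of which have
$\delta_T(J)\ge\tau$. It follows that
\begin{equation}\label{eq:hered}
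\|\pi(C)\|_\infty\le2rQ+\gamma\,\delta_T(C)\qquad
\text{for all }C\subseteq D^*,\quad\text{where }\gamma=r/\tau .
\end{equation}

\smallskip\noindent\emph{Step 3: bounding $\pi$ on all sets.}
Fix a coordinate $j$. Among flows $f$ on $T$ that use at most $\gamma$ times the
capacity of each edge, find one minimizing the $\ell_1$ norm of
$m_j=\pi_j-\dv f$. Here $\dv f$ is the net outflow. Let $J$ be the set of nodes
reachable from $\{m_j>0\}$ in the residual network. By minimality, $m_j\ge0$ on
$J$. Also $m_j\le0$ off $J$, and $f$ saturates the edges leaving $J$.

For $C=D^*\cap J$, every edge leaving $C$ leaves $J$ or leaves $D^*$. So
$\dv f(C)\ge\gamma(\delta_T(C)-2\delta_T(D^*))$, and~\eqref{eq:hered} gives
$m_j(C)\le2rQ+4r\le6rQ$. In the same way $-m_j(D^*\setminus J)\le6rQ$. Thus the
measure $m=\sum_j|m_j|$ satisfies
$$
m(D^*)\le K_2:=12r^2Q,\qquad\text{and}\qquad
\|\pi(D)\|_\infty\le m(D)+\gamma\delta_T(D)\quad\text{for every }D .
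$$

Form a graph $H$ on $V(T)$ from $H_P$ and a copy of $T$ with capacities divided
by $Q$. Join every node $v$ to the terminal on its side of $S$ by an edge of
capacity $\lambda m(v)/K_2$. If $v$ is not free, merge it into that terminal.
Then $X^*$ is a cut of $H$ with $\delta_H(X^*)\le3\lambda$. Every cut $Y$ of $H$
satisfies
\begin{equation}\label{eq:lip}
\|\pi(Y\sd S)\|_\infty\le2K_2\left(1+\frac{\delta_H(Y)}{\lambda}\right),\qquad
\delta_P(Y)\le\delta_H(Y),\qquad u_P(Y)\le\beta\delta_H(Y).
\end{equation}

\smallskip\noindent\emph{Step 4: duality.}
For $\theta\in\mathbb R^r$ with $\|\theta\|_1\le\polylog\cdot\lambda$, consider
the affine function $\ell(Y)=u_P(Y)+\langle\theta,\pi(Y\sd S)\rangle$. We have
$\ell(X^*)\le\beta\lambda$. By~\eqref{eq:lip}, Theorem~\ref{thm:light} applies
with $3\lambda$ in place of $\lambda$ and $K=\polylog$. It gives a cut $Y$ with
$\delta_H(Y)\le\polylog\cdot\lambda$, hence $\|\pi(Y\sd S)\|_\infty\le\polylog$,
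and
$$
\cost_P(Y)+\langle\theta,\pi(Y\sd S)\rangle\le C_1\beta\lambda .
$$
The constant $C_1$ does not depend on the bound on $\theta$. Apply
Fact~\ref{fact:minimax} on the ball $\|\theta\|_1\le2C_1\beta\lambda/\e$. It
yields polynomially many such cuts, which we add to $\mathcal L$, and a uniformly
random one of them satisfies
$$
\E\,\cost_P(Y)+\frac{2C_1\beta\lambda}{\e}\,\|\E\,\pi(Y\sd S)\|_\infty
\le2C_1\beta\lambda .
$$

All nodes of $Y\sd S$ are free, so $w(Y)=k+\langle\Pi(Y\sd S),b\rangle$. Write
$\Pi(Y\sd S)-\pi(Y\sd S)=\sum_ia_ie_i$ with at most $r$ short relations $e_i$ and
real coefficients $a_i$. Round each $a_i$ at random to an adjacent integer
$\tilde a_i$ with mean $a_i$, and let $z=\Pi(Y\sd S)-\sum_i\tilde a_ie_i$. Then
$w(Y)=k+\langle z,b\rangle$, $\E z=\E\,\pi(Y\sd S)$ and
$\|z-\pi(Y\sd S)\|_\infty\le3r$. This proves (b).
\end{proof}

The next lemma is used only in the analysis.

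\begin{lemma}[Absorption]\label{lem:absorb}
Suppose the pieces $P_1,\ldots,P_q$ have subsets of types
$(k_1,\lambda),\ldots,(k_q,\lambda)$, and let $\mathcal L_i$ be the lists from
Lemma~\ref{lem:list}. Then there are $Y_i\in\mathcal L_i$ with
$$
\sum_iw(Y_i)=\sum_ik_i\qquad\text{and}\qquad
\sum_i\cost_{P_i}(Y_i)\lesssim(\beta q+K_3)\lambda,
\qquad\text{where }K_3=(r^3K_0K_1)^2 .
$$
\end{lemma}

\begin{proof}
We build $J=\lceil3r^2(q\e+K_1\sqrt q)\rceil$ \emph{layers}, one after another. A
layer starts empty. While some unreserved piece $P_i$ has a value
$t\in\Sigma_i$ outside the span of the layer, we add $t$ to the layer and reserve
$P_i$. Each layer reserves at most $r$ pieces. By Lemma~\ref{lem:list}(a), a
reserved piece can take weight $k_i$, $k_i+t$ or $k_i-t$ at cost at most
$K_0\lambda$. So the pieces of a layer can change the total weight by any element
of its span.

Let $a$ be the vector of values in the last layer. Each entry of $a$ lies in the
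span of every layer, and the span of $a$ contains $\Sigma_i$ for every unreserved
piece. In the unreserved pieces, draw the pairs $(Y_i,z_i)$ of
Lemma~\ref{lem:list}(b) independently. Then
$w(Y_i)-k_i=\langle M_iz_i,a\rangle$ for a fixed matrix $M_i$ with entries in
$\{0,\pm1\}$. The total error is $\langle e,a\rangle$, where $e=\sum_iM_iz_i$.

Each coordinate of $e$ has mean at most $qr\e$ in absolute value, and variance at
most $qr^2K_1^2$. So $\E\|e\|_1\le J/3$. By Markov's inequality, some outcome has
$\|e\|_1\le J$ and total cost $O(\beta q\lambda)$. For this outcome,
$-\langle e,a\rangle$ is a sum of at most $J$ terms $\pm a_j$. We realize each
term by a different layer, and let the remaining layers contribute zero. The
total weight is now exact. The reserved pieces cost at most
$$
rJK_0\lambda\le\left(3q+3r^3K_0K_1\sqrt q+rK_0\right)\lambda
\lesssim(q+K_3)\lambda .\qedhere
$$
\end{proof}

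\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=K_3$ in Lemma~\ref{lem:pieces}. The algorithm generates every piece
reachable by a sequence of moves within the length bound of that lemma. The
pieces reached by one sequence are disjoint, so there are $n^{O(1)}$ pieces in
all.

For each piece $P$ and each weight, we store the cheapest subset of that weight
among the following candidates:
\begin{itemize}
\item the sets $\emptyset$ and $P$;
\item the lists of Lemma~\ref{lem:list}, for all weights and all powers of two
$\lambda$ between $1/n$ and $n^{O(1)}$ (a call whose hypothesis fails may return
anything);
\item for each available move, the unions of sets stored for the resulting
pieces.
\end{itemize}
The best union of each weight is found by the knapsack dynamic program. Its cost
in $P$ is at most the sum of the costs of its parts. We output the set of weight
$k$ stored for $V$.

To bound its cost, it suffices to choose candidates of total weight $k$ in the
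final pieces of the schedule of Lemma~\ref{lem:pieces}. In an uncut piece we
choose $X\cap P$. These pieces cost $O(\beta\log\log n\cdot\OPT)$ in total. For
every other piece, let $\lambda_P$ be the least power of two that is at least
$\delta_P(X)+u_P(X)/\beta+1/n$. Then $X\cap P$ has type $(w(X\cap P),\lambda_P)$,
and
$$
\sum_P\lambda_P\lesssim\log\log n\cdot\OPT,\qquad
\max_P\lambda_P\lesssim\OPT/K_3 .
$$
Apply Lemma~\ref{lem:absorb} separately for each value of $\lambda_P$. The total
weight is $w(X)=k$. The terms $K_3\lambda$ form a geometric series, so the total
cost is at most a constant times
$$
\beta\log\log n\cdot\OPT+\beta\sum_P\lambda_P+K_3\max_P\lambda_P
\lesssim\alpha(\log\log n)^2\,\OPT .\qedhere
$$
\end{proof}

\section{Small-Set Expansion and Minimum Bisection}\label{sec:sse}

Theorem~\ref{thm:alg} follows from Theorem~\ref{thm:main} and the next statement.

\begin{theorem}\label{thm:sse}
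Small-Set Expansion has an $O((\log n)^{3/4})$-approximation.
\end{theorem}

We round a semidefinite relaxation in two stages. A heat kernel gives sets of
measure $Bs$, with a loss of $\log n/\sqrt{\log B}$. Orthogonal separators then
reduce the measure to $\frac32s$, as in~\cite{BFK}, with a loss of
$\sqrt{\log n\log B}$. The two losses add, and we take $\log B=\sqrt{\log n}$.

\subsection{From negative type to the heat kernel}

For vectors $\{u_x\}$ write $d(x,y)=\|u_x-u_y\|^2$. We use the following
consequence of~\cite{ARV}, stated in~\cite[Theorem 3.1 and Lemma 3.5]{ALN}. If
$d$ satisfies the triangle inequality on at most $n$ points, then for every
$\tau>0$ there is a $1$-Lipschitz map from this metric space to Hilbert space
under which points with $d(x,y)\ge\tau$ are at distance
$\Omega(\tau/\sqrt{\log n})$. We combine it with the standard method of
approximation by Lipschitz extension (see~\cite[Chapter 2]{BL}).

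\begin{lemma}[Lipschitz approximation]\label{lem:approx}
Suppose that $d$ satisfies the triangle inequality and $\|u_x\|^2\le2$ for all
$x$. Then there are vectors $F_x$ with $\|F_x-u_x\|\le\frac12$ and
$\|F_x-F_y\|\lesssim\sqrt{\log n}\cdot d(x,y)$.
\end{lemma}

\begin{proof}
Take an $O(\sqrt{\log n})$-Lipschitz map $\varphi$ with
$\|\varphi(x)-\varphi(y)\|\ge3$ whenever $d(x,y)\ge\frac12$. Let $\{e_x\}$ be
orthonormal. Since $d\le8$, the map $\varphi(x)\oplus\frac12e_x\mapsto u_x$ is
$1$-Lipschitz. Extend it by Kirszbraun's theorem, and let $F_x$ be its value at
$\varphi(x)\oplus0$.
\end{proof}

The passage from a large return probability to a small sparse set, used in the
next proof, is due to Arora, Barak and Steurer~\cite{ABS}.

\begin{lemma}[Heat kernel rounding]\label{lem:heat}
Let $H$ be a graph on a set $U$ of at most $n$ vertices, with $M=\mu(U)\ge s$.
Let $\{u_x\}_{x\in U}$ be as in Lemma~\ref{lem:approx}. Assume that for all
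$x,y$,
$$
\|u_x\|\ge1,\qquad\langle u_x,u_y\rangle\ge0,\qquad
\sum_z\mu(z)\langle u_x,u_z\rangle\le2s,
$$
and that $\sum_{xy}c_{xy}d(x,y)\le\phi M$. Then we can find disjoint sets $A_i$
with
$$
\mu(A_i)\lesssim e^{\sqrt{\log n}}s,\qquad\sum_i\mu(A_i)\ge M/2,\qquad
\sum_i\delta_H(A_i)\lesssim(\log n)^{3/4}\phi M .
$$
\end{lemma}

\begin{proof}
Choose positive lengths $l_{xy}\ge d(x,y)$ with $\sum c_{xy}l_{xy}\le2\phi M$.
Define
$$
m(x)=\mu(x)+\frac1\phi\sum_yc_{xy}l_{xy}+\frac Mn,
$$
so that $m(U)\le6M$. We show that in any $R\subseteq U$ with $\mu(R)\ge M/2$ we
can find a nonempty set $A$ with
\begin{equation}\label{eq:onebump}
m(A)\lesssim e^{\sqrt{\log n}}s\qquad\text{and}\qquad
c(A,R\setminus A)\lesssim(\log n)^{3/4}\phi\,m(A).
\end{equation}
The lemma follows by removing such sets one after another.

On $L_2(R,m)$ consider the Dirichlet form
$\mathcal E(g)=\sum_{xy\subseteq R}(c_{xy}/l_{xy})|g(x)-g(y)|^2$. Let $\mathsf L$
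be its operator, and let $p_t(x,y)\ge0$ be the kernel of $e^{-t\mathsf L}$ with
respect to $m$. They act on vector-valued functions coordinatewise. Take $F$ from
Lemma~\ref{lem:approx}, and put $f(x)=u_x\mu(x)/m(x)$. Since
$\langle u_x,F_x\rangle\ge\frac12$, we have
$$
\langle f,F\rangle\ge M/4,\qquad\|f\|^2\le2M,\qquad\|F\|^2\le24M,\qquad
\mathcal E(F)\le\kappa M/128,
$$
where $\kappa$ is a large constant multiple of $\phi\log n$. Let $\mathsf E$ be
the spectral projection of $\mathsf L$ onto $[0,\kappa]$. Then
$\|F-\mathsf EF\|^2\le M/128$. Hence $\langle\mathsf Ef,F\rangle\ge M/8$, and
$\|\mathsf Ef\|^2\gtrsim M$. For $t=\sqrt{\log n}/\kappa$ this gives
$$
e^{-\sqrt{\log n}}M\lesssim\langle f,e^{-t\mathsf L}f\rangle
=\sum_{x,y\in R}\mu(x)\mu(y)\,p_t(x,y)\langle u_x,u_y\rangle
\le2sM\max_{x,y}p_t(x,y).
$$
The kernel is positive semidefinite, so its maximum is attained on the diagonal.
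Thus $a:=p_t(z,z)\gtrsim e^{-\sqrt{\log n}}/s$ for some $z$.

Let $g=p_{t/2}(z,\cdot)$. Then $\|g\|_1=1$, $\|g\|_2^2=a$ and
$\mathcal E(g)=-\frac{d}{dt}p_t(z,z)$. The function $t\mapsto p_t(z,z)$ is
log-convex, and $p_0(z,z)=1/m(z)\le n/s$. Therefore
$$
\frac{\mathcal E(g)}{a}\le\frac1t\log\frac{p_0(z,z)}{p_t(z,z)}
\lesssim\phi(\log n)^{3/2}.
$$
Put $h=(g-a/4)_+$. Its support has $m$-measure at most $4/a$. Also
$\|h\|_2^2\ge a/2$, because $h^2\ge g^2-ag/2$, and
$\mathcal E(h)\le\mathcal E(g)$. By Cauchy--Schwarz and the definition of $m$,
$$
\sum_{xy\subseteq R}c_{xy}|h(x)^2-h(y)^2|
\le\sqrt{\mathcal E(h)\cdot2\phi\|h\|_2^2}
\lesssim(\log n)^{3/4}\phi\,\|h\|_2^2 .
$$
So some level set of $h$ satisfies~\eqref{eq:onebump}. The algorithm tries all
$z$ and all level sets.
\end{proof}

\subsection{The algorithm}

We need orthogonal separators~\cite{CMM}, in the form stated
in~\cite[Section 2]{BFK}. Suppose that $n$ vectors, together with the origin,
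satisfy the triangle inequality for squared distances, and let $2\le B\le n$.
Then for some $p\ge n^{-O(1)}$ we can sample a set $Z$ such that
\begin{itemize}
\item $\Pr[x\in Z]=p\|u_x\|^2$;
\item $\Pr[y\in Z\mid x\in Z]\le1/B$ whenever $d(x,y)\ge\|u_x\|^2/10$;
\item $Z$ separates $x$ from $y$ with probability
$O(p\sqrt{\log n\log B})\cdot d(x,y)$.
\end{itemize}
We will use this only for vectors with $1\le\|u_x\|^2\le2$. The estimates below
have constant slack, so semidefinite programs and heat kernels need only be
computed to polynomially many bits.

\begin{proof}[Proof of Theorem~\ref{thm:sse}]
Find vectors that, together with the origin, satisfy the triangle inequality for
squared distances, and for which
$$
\sum_x\mu(x)\|u_x\|^2=1,\qquad\sum_{xy}c_{xy}d(x,y)\le\phi,\qquad
\sum_y\mu(y)\langle u_x,u_y\rangle\le s\|u_x\|^2\quad\text{for all }x .
$$
Constraints of the last kind appear in~\cite{RST,BFK}. If $X$ is as in
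Definition~\ref{def:sse}, then $u_x={\bf1}_X(x)/\sqrt{\mu(X)}$ is feasible. The
triangle inequalities with the origin give $\langle u_x,u_y\rangle\ge0$ and
$\bigl|\|u_x\|^2-\|u_y\|^2\bigr|\le d(x,y)$.

Let $U_t=\{x:t\le\|u_x\|^2<2t\}$. We have $\int_0^\infty\mu(U_t)\,dt=\frac12$,
and
$$
\int_0^\infty\Bigl(\delta(U_t)+\frac1t\sum_{xy\subseteq U_t}c_{xy}d(x,y)\Bigr)dt
\le\left(\tfrac32+\ln2\right)\phi .
$$
Choose $t$ for which $M=\mu(U_t)>0$ and the integrand is at most $5\phi M$. If
$M\le s$, return $U_t$. Otherwise divide the vectors by $\sqrt t$, and apply
Lemma~\ref{lem:heat} to $G[U_t]$ with $5\phi$ in place of $\phi$. Since
$\delta(U_t)\le5\phi M$, the resulting sets have
$\sum_i\delta(A_i)\lesssim(\log n)^{3/4}\phi M$ in $G$ as well.

Sample an orthogonal separator $Z\subseteq U_t$, with $B=O(e^{\sqrt{\log n}})$
large enough that $\mu(A_i)\le Bs/6$ for all $i$. Then
$$
\E\sum_i\delta(Z\cap A_i)\lesssim p\,(\log n)^{3/4}\phi M .
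$$
Fix $x\in A_i$. Every $y$ with $d(x,y)<\|u_x\|^2/10$ has
$\langle u_x,u_y\rangle\ge\frac9{10}\|u_x\|^2$, so these points have total
measure at most $\frac{10}9s$. Given $x\in Z$, the other points of $Z\cap A_i$
have expected measure at most $s/6$. So $\mu(Z\cap A_i)\le\frac32s$ with
conditional probability at least $\frac12$.

Let $I$ be the set of indices $i$ with $\mu(Z\cap A_i)\le\frac32s$. We have shown
that $\E\sum_{i\in I}\mu(Z\cap A_i)\ge pM/4$. For a large constant $C$, the
random variable
$$
\sum_{i\in I}\left(\mu(Z\cap A_i)-\frac{\delta(Z\cap A_i)}{C(\log n)^{3/4}\phi}\right)
$$
has mean at least $pM/8$, and it never exceeds $M$. So it is positive with
probability at least $p/8$. When it is positive, one of the sets $Z\cap A_i$ is
as required. Polynomially many samples therefore suffice.
\end{proof}

We finish with the converse to Theorem~\ref{thm:main}.

\begin{claim}\label{claim:converse}
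For nondecreasing $\gamma$, a $\gamma(n)$-approximation for Minimum Bisection
gives a $2\gamma(n^{O(1)})$-approximation for Small-Set Expansion.
\end{claim}

\begin{proof}
Say that vertices are \emph{tied} if they are joined by edges too expensive for
an approximate solution to cut. To cut off exactly $k\le N/2$ of $N$ vertices,
add a new component of $N-2k$ tied vertices and bisect.

Now let $X$ be as in Definition~\ref{def:sse}. Guess
$s'\in[\mu(X),1.1\mu(X)]$, and put
$\mu'(v)=\min\{40n,\lfloor20n\mu(v)/s'\rfloor\}$. Tie $(n+1)\mu'(v)$ new vertices
to each $v$. The size of a set that respects the ties determines its
$\mu'$-measure. So by trying all sizes we find $S$ with $\mu'(S)=\mu'(X)$ and
$\delta(S)\le\gamma(n^{O(1)})\delta(X)$. Since $\mu'(X)\le20n$, no vertex of $S$
or $X$ is affected by the cap $40n$. Hence $|\mu(S)-\mu(X)|\le s'/20$, and $S$ is
as required.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

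\begin{itemize}
\item We have not matched the exponent $1/2$ known for Sparsest Cut. By
Theorem~\ref{thm:main} and Claim~\ref{claim:converse}, Minimum Bisection has a
$(\log n)^{1/2+o(1)}$-approximation if and only if Small-Set Expansion does. In
Section~\ref{sec:sse}, the extra factor $(\log n)^{1/4}$ comes from balancing
$\sqrt{\log n/\log B}$ against $\sqrt{\log B}$.

\item One factor of $\log\log n$ in Theorem~\ref{thm:main} is the number of
rounds in Lemma~\ref{lem:pieces}. The other is the number of peeling steps needed
to overcome the polylogarithmic loss of a tree. We do not know whether a
reduction with constant loss exists.

\item Some bound on the weights is necessary. For weights written in binary,
deciding whether Exact Cut is feasible is the Subset Sum problem.

\item The running time is a polynomial of large degree, mainly because of the
enumeration of schedules and short relations. It would be interesting to obtain
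the same ratio by rounding a single natural relaxation.
\end{itemize}

\end{document}
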